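# Quasi-equilibrium and available entropy in aging dynamics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the two premises of the Franz–Virasoro interpretation of aging for the Langevin dynamics of the spherical $p$-spin model, for all $p\ge3$ and $0<T\le T_d$. On short time scales the spins follow a Boltzmann measure restricted to one threshold state. On the aging scale the trajectories issued from a given configuration reach a sub-exponential number of such states. The second result follows from a uniform bound on the entropy available near any point of the landscape, whose growth with free energy is set by the fluctuation-dissipation ratio. We also prove that the entropy balance proposed for the response fails when time is sent to infinity before the field is sent to zero, and we derive a bound that replaces it.

## I. Introduction

A mean-field glass quenched below its dynamical temperature $T_d$ appears thermalized on short time scales and keeps evolving on long ones. In the solution of the spherical $p$-spin model by Cugliandolo and Kurchan [1], the slow response is smaller than in equilibrium by a constant factor $x$, the fluctuation-dissipation ratio (FDR). The same number occurs in the statics, where $\beta x$ is the slope of the configurational entropy at the threshold.

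Franz and Virasoro [2] explained this coincidence in three steps:

1. At fixed slow variables, the spins follow a Boltzmann measure restricted to one quasi-state.
2. A single history has no access to the extensive entropy of the threshold states.
3. The entropy spent in acquiring a magnetization must therefore be recovered by climbing in free energy, at the rate $\beta x$.

The first step was a hypothesis. The second rested on a count of the neighbours of a typical threshold state [3]. The dynamical entropies that would test the picture were left uncomputed.

Later non-rigorous work has supported these ideas through dynamical TAP equations [4], chains of constrained Boltzmann measures [5], and finer counts of neighbouring states [6]. Those counts are centred on typical states, which need not be the ones visited. Local equilibration is still an assumption in the most recent asymptotic solutions [7]. On the rigorous side, the dynamical equations are established [8], and the energy is known to reach the threshold in the limit $T\to0$ [9]. We know of no proof of step 1 or step 2.

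In this paper we prove both steps, with no ansatz for the two-time functions. We then show that step 3 needs correcting. Entropy becomes available at a *rate* per unit of decorrelation, proportional to $\beta x$ times the excess free energy. This changes the balance by a factor $p$. The corrected inequality and a second, dynamical one are compatible only at the known value of the anomalous response. Both inequalities are proved. Combining them requires a description of the state in the field, which we assume.

Section II fixes the notation. Section III proves the quasi-equilibrium hypothesis. Section IV bounds the available entropy, and Section V applies the bound to aging trajectories. Section VI treats the response to a field. The longer computations are in the Appendix.

## II. A short review

The spins lie on the sphere $|\sigma|^2=N$, with uniform probability measure $\omega$. We write $\langle a,a'\rangle=a\cdot a'/N$. With independent standard Gaussian couplings $J$,

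$$
H(\sigma)=N^{-\frac{p-1}2}\sum J_{i_1\dots i_p}\sigma_{i_1}\cdots\sigma_{i_p},\qquad
\mathbb E\,H(\sigma)H(\sigma')=N\xi(\langle\sigma,\sigma'\rangle),\qquad \xi(k)=k^p .
\tag{1}
$$

Throughout, $p\ge3$ and $0<T=1/\beta\le T_d$, where $T_d^2=p(p-2)^{p-2}/(p-1)^{p-1}$.

The dynamics starts from $\omega$. It is the diffusion on the sphere with generator $T\Delta-\nabla U\cdot\nabla$, where $U=H-h\,b\cdot\sigma$ and $b=(1,\dots,1)$. Its Gibbs measure is $\pi$. The field $h$ is zero except in Lemma 1 and Section VI. We put

$$
e(t)=\mathbb E H(\sigma_t)/N,\qquad M(t)=\mathbb E\langle b,\sigma_t\rangle,\qquad C(t,s)=\mathbb E\langle\sigma_t,\sigma_s\rangle .
$$

Let $P_{t|s}$ be the law of $\sigma_t$ given $J$ and $\sigma_s$, and let $m_{t|s}$ be its mean. Then $Q(t|s)=\mathbb E\langle m_{t|s},m_{t|s}\rangle$ is the overlap of two clones that separate at time $s$ [10]. It is continuous and nondecreasing in $s$, and $C(t,s)^2\le Q(t|s)$.

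With KL the relative entropy, define

$$
S(\nu)=-\tfrac1N\,\mathrm{KL}(\nu\|\omega),\qquad S(t|s)=\mathbb E\,S(P_{t|s}).
$$

The value $s=-\infty$ means conditioning on $J$ only, and we then write $S(t)$. The dynamical free energy decreases:

$$
\partial_t\,[\,e-hM-TS(t|s)\,]=-T^2\,\mathcal I(t|s),\qquad
\mathcal I(t|s)=\frac1N\,\mathbb E\int\Big|\nabla\log\frac{dP_{t|s}}{d\pi}\Big|^2dP_{t|s}.
\tag{2}
$$

**Limits.** We send $N\to\infty$ first. The functions $e$ and $M$ are uniformly Lipschitz, and the free energy is monotone and bounded. Hence every sequence of sizes has a subsequence along which $e(t)$, $M(t)$ and $S(t)$ converge for all $t$. We fix any such subsequence. Next the age $t$ tends to infinity, and last a lag $\tau$. The symbol $o(1)$ refers to this iterated limit, taken in probability for random quantities.

**Threshold states.** We need three functions of an overlap:

$$
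\begin{gathered}
\varphi(k)=\frac T{1-k}+\beta[\xi'(1)-\xi'(k)],\qquad
\zeta(k)=\xi(1)-\xi(k)-(1-k)\xi'(k),\\
S_{\rm in}(k)=\tfrac12\log(1-k)-\tfrac12\beta^2\zeta(k).
\end{gathered}
\tag{3}
$$

For $T\le T_d$, the minimum of $\varphi$ on $[0,1)$ is attained at the largest root $q$ of $\beta^2\xi''(q)(1-q)^2=1$. One has $1-q\le1/(p-1)$, and $\varphi$ increases on $[q,1)$. The threshold values are

$$
\begin{gathered}
E_{\rm th}=-\frac{2\sqrt{\xi''(1)}}p,\qquad
e_{\rm th}=\frac{T-\varphi(q)}p=E_{\rm th}\,q^{p/2}-\beta\zeta(q),\\
S_{\rm th}=S_{\rm in}(q),\qquad F_{\rm th}=e_{\rm th}-TS_{\rm th}.
\end{gathered}
\tag{4}
$$

Following [2], we attach a quasi-state to each critical point $w$ of $H$ on the sphere with energy $E=H(w)/N$ near $E_{\rm th}$. Its magnetizations are $\sqrt q\,w$, and its free energy is $F=F_{\rm th}+q^{p/2}(E-E_{\rm th})$.

For $E_{\rm th}\le E\le0$, the complexity of critical points is $\frac12\log(p-1)-\frac{p-2}p(E/E_{\rm th})^2$ [11]. We call its threshold value $\Sigma_{\rm th}$. Its slope there with respect to $F$ is $\beta x$, where

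$$
x=\frac{(p-2)(1-q)}q,\qquad \beta x\,q^{p/2}=\frac{p-2}{\sqrt{\xi''(1)}} .
\tag{5}
$$

## III. The quasi-equilibrium hypothesis

The measure proposed in [2] is a Boltzmann measure on a band around the slow magnetization $m$, with the unstable directions projected out. We implement both constraints by a subspace $V\ni m$ with orthogonal projector $\Pi_V$:

$$
d\pi_{m,V}=Z_{m,V}^{-1}\,\exp\big[-\beta H(\sigma)-\Lambda|\Pi_V(\sigma-m)|^2\big]\,d\omega .
\tag{6}
$$

**Theorem 1.** *We have*

$$
e(t)\to e_{\rm th},\qquad Q(t|t-\tau)\to q,\qquad S(t|t-\tau)\to S_{\rm th}.
$$

*For every $\iota>0$ there are constants $n,\Lambda$ and subspaces $V(J,m)$ of dimension at most $n$ such that, with $m=m_{t|t-\tau}$,*

$$
\tfrac1N\,\mathbb E\,\mathrm{KL}\big(P_{t|t-\tau}\,\big\|\,\pi_{m,V}\big)\le\iota+o(1).
$$

By convexity of KL, the same bound holds for the law of $\sigma_t$ given only $J$ and $m$. This is the hypothesis of [2], on the extensive scale. The limits of $e$ and $Q$ are those predicted in [1]; we obtain them on the way.

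The proof squeezes the entropy between two bounds, using three lemmas proved in the Appendix.

The lower bound combines local stationarity [12] with a pinning field [13]. Let $\mu(t)=T-pe(t)+hM(t)$, and let $q(t)\in[q,1)$ solve $\varphi(q(t))=\max\{\mu(t),\varphi(q)\}$. Since $\mu(t)$ is bounded, $q(t)$ stays away from 1.

**Lemma 1.** *For any $h$,*

$$
\mu(t)=\varphi(q(t))+o(1),\qquad Q(t|t-\tau)=q(t)+o(1),\qquad S(t|t-\tau)\ge S_{\rm in}(q(t))-o(1).
$$

The upper bound adapts Subag's method of many orthogonal replicas [14].

**Lemma 2.** *Given $\iota>0$ and $Q_1<1$, there are $n,\Lambda$ such that the following holds with probability tending to one. Every $m$ with $k=\langle m,m\rangle\le Q_1$ lies in a subspace $V$ of dimension at most $n$ for which*

$$
\tfrac1N\log Z_{m,V}\le-\beta H(m)/N+S_{\rm in}(k)+\beta^2\zeta(k)+\iota .
\tag{7}
$$

The third lemma is a martingale form of the algorithmic threshold of [15,16]. Define

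$$
D(m)=\frac{H(m)}N-E_{\rm th}\langle m,m\rangle^{p/2},\qquad
G(m)=N\nabla D(m)=\nabla H(m)+2\sqrt{\xi''(\langle m,m\rangle)}\;m .
$$

**Lemma 3.** *Fix $t$. Up to errors that vanish as $N\to\infty$, uniformly in $0\le u\le v\le t$,*

$$
0\le\mathbb ED(m_{t|u})\le\mathbb ED(m_{t|v}),\qquad
\tfrac1N\,\mathbb E\big|G(m_{t|u})-\mathbb E[G(m_{t|u})\,|\,J]\big|^2\le c_p\,\mathbb ED(m_{t|u}),
$$

*where $c_p$ depends only on $p$.*

*Proof of Theorem 1.* For any measure $\nu$,

$$
\tfrac1N\mathrm{KL}(\nu\|\pi_{m,V})=\beta\,\frac{\nu(H)}N-S(\nu)+\frac\Lambda N\,\nu\big(|\Pi_V(\sigma-m)|^2\big)+\frac1N\log Z_{m,V}.
\tag{8}
$$

Take $\nu=P_{t|t-\tau}$, its mean $m$, and the subspace of Lemma 2. The covariance of $\nu$ is bounded uniformly in $N$, and $\langle m,m\rangle$ concentrates (Appendix A). So the term in $\Lambda$ is $O(1/N)$. With $k=q(t)$, equations (7) and (8) give

$$
\tfrac1N\mathbb E\,\mathrm{KL}+\beta\,\mathbb ED(m)+\big[S(t|t-\tau)-S_{\rm in}(k)\big]
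\le\beta\big[e(t)-E_{\rm th}k^{p/2}+\beta\zeta(k)\big]+\iota+o(1).
\tag{9}
$$

By Lemma 1, $pe(t)=T-\varphi(k)+o(1)$. For the pure model,

$$
p\zeta(k)=\xi'(1)-\xi'(k)-k(1-k)\xi''(k),\qquad pE_{\rm th}k^{p/2}=-2k\sqrt{\xi''(k)}.
$$

The bracket on the right of (9) therefore equals

$$
-\frac kp\left(\sqrt{\frac T{1-k}}-\sqrt{\beta(1-k)\xi''(k)}\right)^2+o(1).
$$

Each of the three terms on the left of (9) is at least $-o(1)$, and $\iota$ is arbitrary. Hence the square vanishes in the limit, which forces $q(t)\to q$. All the claims follow, together with

$$
\mathbb ED(m_{t|t-\tau})=o(1).\qquad\square
\tag{10}
$$

## IV. The available entropy

To bound what a trajectory can reach, we need a count that is valid around every point and includes approximate critical points. For $\mu\in\mathbb R$ and $f\in\mathbb R^N$, let

$$
\mathcal C(\mu,f)=\{\,w:\ |w|^2=N,\ \ |\nabla H(w)+\mu w-f|\le\gamma\sqrt N\,\}.
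$$

For $0<\delta\le1$, define

$$
\Sigma_\mu(\delta)=\frac12\log r-\vartheta\,\frac{r-1}{r+1},\qquad
r=\frac{\delta\,\xi''(1)}{\xi'(1)-\xi'(1-\delta)},\qquad
\vartheta=\min\Big\{1,\frac{\mu^2}{4\xi''(1)}\Big\}.
\tag{11}
$$

This function is nonnegative and nondecreasing in $\delta$.

**Theorem 2.** *Let $\xi$ be any finite mixture of degrees at least two. Given $\mu,\delta$ and $\epsilon,\iota>0$, there is $\gamma>0$ such that the following holds with probability tending to one. For every $f$ and every ball of radius $\sqrt{\delta N}$, any $\epsilon\sqrt N$-separated subset of $\mathcal C(\mu,f)$ inside the ball has at most $e^{N[\Sigma_\mu(\delta)+\iota]}$ points.*

The proof is in Appendix E. In the pure model a critical point has $\mu=-pE$. At $\delta=1$, equation (11) then reproduces the complexity quoted in Section II.

For small $\delta$, put

$$
a=\frac{r-1}{r+1}=\frac{(p-2)\delta}4+O(\delta^2),
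$$

so that $\Sigma_\mu=(1-\vartheta)a+O(a^3)$. For $E_{\rm th}\le E\le0$ we have $1-\vartheta\le2(E-E_{\rm th})/|E_{\rm th}|$. Using (5),

$$
\Sigma_\mu(\delta)\le\frac p4\,\beta x\,(F-F_{\rm th})\,\delta\,[1+O(\delta)]+O(\delta^3).
\tag{12}
$$

At the threshold only the cubic term remains. Around a typical state the exponent is 5 [3]. The exponent 3 holds around all states, and it is enough for our purpose.

Now fix $w_0$ and $f_1,\dots,f_n$. Consider chains with $w_j\in\mathcal C(\mu,f_j)$ and $|w_j-w_{j-1}|^2\le\delta N$. Choose a maximal $\epsilon\sqrt N$-separated subset of each $\mathcal C(\mu,f_j)$, and replace $w_j$ by its nearest element. Applying Theorem 2 at each step, we see that the replacement produces at most

$$
\exp\Big\{Nn\big[\Sigma_\mu\big((\sqrt\delta+2\epsilon)^2\big)+\iota\big]\Big\}
\tag{13}
$$

sequences. If $\mu$ varies in a compact interval, finitely many values suffice, and (13) holds with the largest $\Sigma_\mu$, up to a factor independent of $N$.

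Thus, for small steps and total squared length $L=n\delta$, the available entropy is at most $\frac p4\beta x(F-F_{\rm th})L$. The entropy $\Sigma_{\rm th}$ does not appear.

## V. The entropy of an aging trajectory

The dynamical configurational entropy of [2] is the total entropy minus that of one quasi-state. By Theorem 1 we may define it as $\mathcal S(t)=S(t)-S_{\rm th}$.

**Theorem 3.** *Fix $0<Q_0<1$. The following hold uniformly over the times $0\le s\le t-\tau$ with $Q(t|s)\ge Q_0$, and in particular whenever $C(t,s)^2\ge Q_0$.*

1. *For every $\epsilon>0$ there is a set $\mathcal A$ of at most $e^{\epsilon N}$ points, determined by $J$ and $\sigma_s$, such that $m_{t|t-\tau}$ is within $\epsilon\sqrt N$ of $\mathcal A$ with probability $1-o(1)$.*
2. *$S(t|s)=S_{\rm th}+o(1)$.*
3. *$\mathcal S(t)$ has a limit $\mathcal S_\infty$, with $\max\{0,\beta F_{\rm th}\}\le\mathcal S_\infty\le\Sigma_{\rm th}$. The mutual information per spin between $\sigma_s$ and $\sigma_t$, given $J$, is $\mathcal S_\infty+o(1)$.*

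*Proof.* The real trajectory could be very irregular, so we do not follow it. We follow the martingale $u\mapsto m_{t|u}$, whose squared length is known.

Let $L=\log(1/Q_0)$. Choose times $s=u_0\le\dots\le u_n=t-\tau$ such that $Q_j=Q(t|u_j)$ satisfies $Q_j/Q_{j-1}\le e^{L/n}$. Let $w_j$ be $m_{t|u_j}$ rescaled to the sphere. Overlaps concentrate, and the martingale property gives $\mathbb E\langle m_{t|u_j},m_{t|u_{j-1}}\rangle=Q_{j-1}$. Therefore

$$
\frac{|w_j-w_{j-1}|^2}N=2\Big(1-\sqrt{Q_{j-1}/Q_j}\Big)+o(1)\le\frac Ln+o(1).
$$

By (10) and Lemma 3, $\mathbb ED(m_{t|u_j})=o(1)$ for every $j$. So $G(m_{t|u_j})$ is within $o(\sqrt N)$ of a vector that depends only on $J$. With $\mu_*=2\sqrt{\xi''(1)}$, homogeneity gives

$$
G(m)=\langle m,m\rangle^{(p-1)/2}\,[\nabla H(w)+\mu_*w].
$$

Hence, for any fixed $\gamma$, we have $w_j\in\mathcal C(\mu_*,f_j)$ with probability $1-o(1)$, where $f_j$ depends only on $J$.

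At $\mu_*$ we have $\vartheta=1$. Taking the separation and $\iota$ small enough, the exponent per spin in (13) is $O(L^3/n^2)$. This is below $\epsilon$ for large $n$. Let $\mathcal A$ consist of the last points of the sequences in (13), multiplied by $\sqrt q$. This proves item 1.

For item 2, the Markov property gives $S(t|s)\ge S(t|t-\tau)=S_{\rm th}+o(1)$. Conversely, let $\hat m$ be the point of $\mathcal A$ nearest to $m=m_{t|t-\tau}$. Conditioning on $\hat m$ lowers the entropy per spin by at most $\epsilon$.

Apply (8) to the law of $\sigma_t$ given $(J,\sigma_s,\hat m)$, with reference measure $\pi_{\hat m,V(\hat m)}$. The subspace is determined before time $t-\tau$, so

$$
\mathbb E|\Pi_V(\sigma_t-\hat m)|^2\le O(1)+\mathbb E|m-\hat m|^2 .
$$

Using $\mathrm{KL}\ge0$ together with (7), (10) and (4), we obtain

$$
S(t|s)\le S_{\rm th}+\iota+O\big((1+\Lambda)\epsilon\big)+o(1).
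$$

We choose $\iota$ first, which fixes $\Lambda$, and then $\epsilon$.

For item 3, both the free energy and the energy converge, and so does $S(t)$. The free energy starts at zero and decreases, which gives $\mathcal S_\infty\ge\beta F_{\rm th}$. Also $S(t)\ge S(t|t-\tau)$, which gives $\mathcal S_\infty\ge0$. For the upper bound, repeat the proof of item 2 with $s=-\infty$, taking $\mathcal A$ from Theorem 2 with $\delta=1$. Finally, the mutual information is $S(t)-S(t|s)$. $\square$

Two clones may thus separate until their overlap is any small positive number, while the entropy of their ensemble remains that of a single state. On the extensive scale, the information on the initial state is conserved as the correlation decays.

This information is extensive at least for large $p$. From (4) and $1-q\le1/(p-1)$,

$$
\Sigma_{\rm th}-2\beta-\tfrac12\beta^2\le\mathcal S_\infty\le\Sigma_{\rm th}.
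$$

Since $T_d>e^{-1/2}$ for all $p$, the ratio $\mathcal S_\infty/\Sigma_{\rm th}$ tends to 1 as $p\to\infty$ at any fixed $T\le e^{-1/2}$.

## VI. The response to a field

The quantity $e(t)-TS(t|t-\tau)$ is the zero-field free energy of the state occupied in the field. The dynamics limits how high it can be.

**Theorem 4.** *For any $h$,*

$$
e(t)-TS(t|t-\tau)\le F_{\rm th}+\frac{hM(t)}p+o(1).
\tag{14}
$$

*Proof.* By Lemma 1, with $k=q(t)\ge q$, the left side is at most

$$
\frac{hM}p+\frac{T-\varphi(k)}p-TS_{\rm in}(k)+o(1).
$$

From (3), $TS_{\rm in}'=-\frac12(1-k)\varphi'$. So the derivative in $k$ is $\varphi'(k)\big[\frac{1-k}2-\frac1p\big]$. This is nonpositive on $[q,1)$, because $1-k\le1/(p-1)\le2/p$. The maximum is therefore at $k=q$. $\square$

In [2] the state in the field is a zero-field quasi-state, with free energy $F_{\rm th}+\Delta F$ and magnetization $M_{\rm sl}$, polarized with the equilibrium susceptibility. To leading order in $h$,

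$$
M=\beta h(1-q)+M_{\rm sl},\qquad e-TS=F_{\rm th}+\Delta F+\tfrac12\beta h^2(1-q).
\tag{15}
$$

The balance proposed there, for $t\to\infty$ before $h\to0$, is $M_{\rm sl}^2/2q=\beta x\,\Delta F$, with $M_{\rm sl}=\beta xqh$. It gives $e-TS=F_{\rm th}+hM/2$. Theorem 4 excludes this for every $p\ge3$.

Section IV tells us what to put in its place. Let $w_0$ be a configuration produced by the zero-field dynamics. Consider a chain of $n$ quasi-states starting from $w_0$, with steps $|w_j-w_{j-1}|^2\le\delta N$ and free energies at most $F_{\rm th}+\Delta F$. Suppose that $\langle w_i,w_j\rangle\le e^{-|i-j|\delta/2}$, which is the decay found in [1]. Let $M_{\rm sl}$ be the mean of $\sqrt q\,\langle b,w_j\rangle$ along the chain, and let $\mu$ correspond to $F_{\rm th}+\Delta F$.

**Corollary.** *As $N\to\infty$, with probability tending to one, every such chain satisfies $M_{\rm sl}^2/2q\le\Sigma_\mu(\delta)\coth(\delta/4)+o(1)$. As $\delta\to0$ this gives*

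$$
\frac{M_{\rm sl}^2}{2q}\le p\,\beta x\,\Delta F .
\tag{16}
$$

*Proof.* By rotational invariance we may take $b$ uniform on the sphere and independent of $(J,w_0)$. For a fixed vector $v$,

$$
\mathbb P(|\langle b,v\rangle|\ge a)\le2e^{-Na^2/(2\langle v,v\rangle)}.
$$

Take $v=\sum_{j=1}^nw_j$, for which $\langle v,v\rangle\le n\coth(\delta/4)$. A union bound over the sequences in (13), with $\epsilon$ and $\iota$ arbitrarily small, gives $\langle b,v\rangle^2\le2n\Sigma_\mu(\delta)\langle v,v\rangle+o(1)$. This is the first claim, and (12) gives (16). $\square$

The last step of this section is conditional. Assume, in the spirit of [2], that (15) holds and that the slow motion in a weak field is such a chain, along which $M_{\rm sl}$ and $\Delta F$ settle to their long-time values. We have not proved this assumption. Under it, (14), (16) and the identity $(p-2)(1-q)=xq$ give

$$
\frac{M_{\rm sl}^2}{2\beta xq}\;\le\;p\,\Delta F\;\le\;hM_{\rm sl}-\tfrac12\beta xq\,h^2 .
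$$

The two outer terms say that $(M_{\rm sl}-\beta xqh)^2\le0$. Therefore

$$
M_{\rm sl}=\beta xq\,h,\qquad \Delta F=\frac{\beta xq\,h^2}{2p}.
$$

The anomalous response is the only one allowed by both bounds. We did not use the postulate of [2] that a small force leaves the rate of entropy decrease unchanged. The climb in free energy is $p$ times smaller than was proposed there.

## VII. Summary and conclusions

The two premises of the quasi-equilibrium interpretation are theorems for the spherical $p$-spin model at all $0<T\le T_d$. The fast variables sample a restricted Boltzmann measure. The entropy explored from a given configuration remains that of one threshold state through any finite amount of decorrelation.

Above the threshold, the available entropy is bounded by a rate proportional to the FDR. The balance based on the global slope of the complexity fails at infinite time. Under the assumption of Section VI, the balance based on this rate gives the correct response.

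Several questions remain open. We have not decided whether $\mathcal S_\infty=\Sigma_{\rm th}$ at finite $p$. Theorem 3 does not cover times at which the overlap of the clones tends to zero. Theorem 4 does not cover the limit $h\to0$ at fixed age. For mixed models only Theorem 2 is established.

## Appendix

### A. Standard estimates

**(a)** Let $K$ be the least number such that $\|\nabla^jH(w)\|\le KN^{1-j/2}$ for $0\le j\le3$ and $|w|\le2\sqrt N$. For some constants $K_0,c_0$, we have $\mathbb P(K>K_0+a)\le e^{-c_0Na^2}$; this is Gaussian concentration applied to the bounds in [9,15]. At fixed times, the observables and linearized flows below are bounded by $e^{O(K)}$. We may therefore discard the event $K>K_0+1$ and treat $K$ as a constant. The same applies to $|g|/\sqrt N$ for a standard Gaussian vector $g$.

**(b)** The spectral distribution of $\nabla^2H(w)$ converges in probability, uniformly in $|w|\le2\sqrt N$, to the semicircle of radius $2\sqrt{\xi''(\langle w,w\rangle)}$. Indeed, at fixed $w$ the Hessian is a GOE matrix up to finite rank, and deviations have probability $e^{-cN^2}$. A net and (a) give uniformity, as in [15].

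**(c)** The Bakry–Émery curvature of the dynamics is at least $-O(K)$. We use four standard consequences [17].

- For $s\ge0$, the covariance matrix of $P_{t|s}$ has norm $O(1)$ at fixed lag.
- The relative Fisher information in (2) grows by at most a factor $e^{O(Ku)}$ in time $u$.
- $\mathrm{KL}(P_{s+1|s}\|\pi)=O(N)$, uniformly in $s$.
- Adding a vector field $a$ to the drift changes $\mathbb E\Psi(\sigma_u)$, to first order, by $\int_0^u\mathbb E[\nabla\Psi(\sigma_u)\cdot\mathcal J_{u,v}\,a(\sigma_v)]\,dv$.

Here $\mathcal J_{u,v}$ is the damped parallel transport, extended by zero in the normal direction. Its norm is at most $e^{O(K(u-v))}$. It also transports displacements of the starting point. For branching trajectories one sums over the branches.

**(d)** Write $H=\sum_IJ_I\phi_I$. A variation of $J_I$ is the drift perturbation $-\nabla\phi_I$. Differentiating (1), with $\xi$ evaluated at $\langle z,w\rangle$,

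$$
\begin{aligned}
\sum_I\partial_i\phi_I(z)\,\partial_l\phi_I(w)&=\xi'\delta_{il}+\xi''w_iz_l/N,\\
\sum_I\partial_i\partial_j\phi_I(z)\,\partial_l\phi_I(w)&=\xi''(\delta_{il}w_j+\delta_{jl}w_i)/N+\xi'''w_iw_jz_l/N^2 .
\end{aligned}
\tag{17}
$$

The first line gives $\sum_I(a\cdot\nabla\phi_I)^2=O(|a|^2)$. An overlap has gradient $O(N^{-1/2})$. Now apply (c) and the Poincaré inequalities for $J$, $\sigma_0$, $g$ and the thermal noise. They show that any overlap between two points of a finite branching family of trajectories has variance $O(1/N)$. The same holds for the overlaps of the $m_{t|u}$, which are conditional expectations of these.

### B. Proof of Lemma 1

Consider first a sequence $(N,s,t)$ with $t-s\ge1$, and with $N$ as large as needed given $t$. Assume that $\mathcal I(t|s)\to0$ and $\mu(t)\to\mu$. We allow $s=-\infty$.

**Pinned dynamics.** Fix $\lambda\ge0$ and set $y=\lambda\sigma_t+\sqrt\lambda\,g$. Run two clones $z_u,z'_u$ from $\sigma_t$ in the potential $U-T\,y\cdot z$. Let $\mathcal L$ be their generator and $\pi_y\propto e^{y\cdot z}\pi$ their Gibbs measure.

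Let $\nu_u$ be the law of $z_u$ given $(J,\sigma_s,y)$. Bayes' formula gives $\nu_0\propto e^{y\cdot z}P_{t|s}$, so pinning does not change the mean relative Fisher information. By (c), the vector $a_u=\nabla\log(d\nu_u/d\pi_y)$ satisfies $\mathbb E\nu_u(|a_u|^2)=o(N)$ for bounded $u$. Integration by parts on the sphere gives

$$
\nu_u(\Psi_1\mathcal L\Psi_2)=-T\nu_u(\nabla\Psi_1\cdot\nabla\Psi_2)-T\nu_u(\Psi_1\nabla\Psi_2\cdot a_u).
\tag{18}
$$

With $\Psi_1=1$, this shows that averages of functions with gradient $O(N^{-1/2})$ are constant in $u$, up to $o(1)$.

Let $\psi_u(z)$ be the mean position at time $u$ starting from $z$. Define

$$
\begin{gathered}
\hat C(u,v)=\mathbb E\langle z_u,z_v\rangle=\mathbb E\,\nu_v(\langle z,\psi_{u-v}\rangle),\qquad
\tilde C(u,v)=\mathbb E\langle z_u,z'_v\rangle=\mathbb E\,\nu_0(\langle\psi_u,\psi_v\rangle),\\
R(u,v)=\tfrac1N\,\mathbb E\,\mathrm{Tr}\,\mathcal J_{u,v}.
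\end{gathered}
$$

Equation (18) gives, up to $o(1)$,

$$
\partial_v\hat C=-\partial_u\hat C=TR,\qquad \partial_u\tilde C=\partial_v\tilde C .
$$

These functions are locally uniformly Lipschitz. Along a subsequence, therefore, $\hat C(u,v)\to c(u-v)$ and $\tilde C(u,v)\to c(u+v)$, with $c(0)=1$. The kernel $c(u+v)$ is positive semidefinite, so $c$ is nonnegative and convex. Being bounded, it is nonincreasing.

**Average over the couplings.** We compute $-\mathbb E\langle z_u-z'_u,\nabla H(z_u)\rangle$ by Gaussian integration by parts in $J$. Suppose that a perturbation inserted at an earlier point $w$ is transported to $z_u$ and $z'_u$ by operators $\mathcal K$ and $\mathcal K'$. By (17), it contributes

$$
\xi'(\langle z_u,w\rangle)\,\frac{\mathrm{Tr}(\mathcal K-\mathcal K')}N+\xi''(\langle z_u,w\rangle)\,\langle z_u-z'_u,w\rangle\,\frac{\mathrm{Tr}\,\mathcal K}N+O(1/N).
$$

By (d), the overlaps may be replaced by their means.

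If $w$ precedes the branching, the operators include the effect transmitted through $y$. They are bounded and symmetric under exchange of the clones, so the expectation is $o(1)$. The whole aging history thus cancels.

The points $w=z_v$ and $w=z'_v$ contribute $\int_0^u\Gamma(\hat C,\tilde C)R\,dv$, where

$$
\Gamma(a,k)=\xi'(a)-\xi'(k)+(a-k)\xi''(a).
$$

The Lagrange multiplier of the pinned dynamics is

$$
\mu_u=T-pH(z_u)/N+\langle hb+Ty,z_u\rangle+O(1/N),
$$

and its mean tends to $\mu+T\lambda$. In Itô's formula for the two clones the fields cancel by symmetry, leaving

$$
\tfrac12\tfrac d{du}\tilde C(u,u)=\mathbb E\langle z_u-z'_u,\nabla H(z_u)\rangle+\mathbb E\big[\mu_u(1-\langle z_u,z'_u\rangle)\big]-T+o(1).
$$

Passing to the limit, first in integrated form,

$$
-\dot c(2u)=T-(\mu+T\lambda)[1-c(2u)]+\beta\int_0^u\Gamma\big(c(u-v),c(u+v)\big)\,\partial_vc(u-v)\,dv .
\tag{19}
$$

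**The plateau.** For $a\ge k\ge0$, the function $\Gamma$ is nonnegative and nonincreasing in $k$. Moreover,

$$
\int_k^1\Gamma(a,k)\,da=(1-k)[\xi'(1)-\xi'(k)].
$$

Equation (19) excludes $c\equiv1$, so $q_\lambda:=c(\infty)<1$. Letting $u\to\infty$ in (19) gives $\varphi(q_\lambda)=\mu+T\lambda$.

If $k=c(2u)\in(q_\lambda,1)$, convexity and (19) give

$$
0<-\dot c(2u)\le(1-k)\,[\varphi(k)-\mu-T\lambda].
$$

So $q_\lambda$ is the largest root of $\varphi=\mu+T\lambda$. In particular $\mu\ge\varphi(q)$ and $q_\lambda\ge q$, and $q_\lambda$ does not depend on the subsequence.

**The entropy.** Let $\mathrm{mmse}(\lambda)=\frac1N\mathbb E\,\mathrm{Tr\,Cov}(\nu_0)$. By (18), the mean of $\nu_u$ moves by $o(\sqrt N)$. Jensen's inequality then gives $1-\mathrm{mmse}(\lambda)\le\tilde C(u,u)+o(1)$ for each $u$. Hence

$$
\liminf\mathrm{mmse}(\lambda)\ge1-q_\lambda .
$$

Take a large value $\lambda=\lambda_1$ and write $\nu=P_{t|s}$. The mean mutual information between $\sigma_t$ and $y$ is $\frac N2\int_0^{\lambda_1}\mathrm{mmse}\,d\lambda$ [18]. With $\omega$ in place of $\nu$, it is at most $\frac N2\log(1+\lambda_1)$.

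The law of $y$ under $\omega$ is radial, and $|y|$ has the same law under $\nu$ and $\omega$. So the difference of these two informations is the relative entropy between the two laws of $y$. It bounds $\mathrm{KL}(\nu'\|\omega)$, where $\nu'$ is the law of $\sqrt N\,y/|y|$ under $\nu$.

The HWI inequality on the sphere [19] reads

$$
\mathrm{KL}(\nu\|\omega)\le\mathrm{KL}(\nu'\|\omega)+W_2(\nu,\nu')\,\Big[\nu\big(|\nabla\log(d\nu/d\omega)|^2\big)\Big]^{1/2}.
$$

Here the Wasserstein distance is $O(\sqrt{N/\lambda_1})$, and the bracket is $O(N)$ on average. By Fatou's lemma,

$$
\liminf S(t|s)\ge\frac12\int_0^{\lambda_1}(1-q_\lambda)\,d\lambda-\frac12\log(1+\lambda_1)-O(\lambda_1^{-1/2}).
$$

Change variables with $d\lambda=\beta\varphi'(k)\,dk$. We use $\lambda_1(1-q_{\lambda_1})\to1$ and $\int_k^1(1-a)\xi''(a)\,da=\zeta(k)$. As $\lambda_1\to\infty$, the right side tends to $S_{\rm in}(q_0)$.

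**Choice of times.** The unconditioned free energy converges as $t\to\infty$. By (2) and (c), $\mathcal I(t|-\infty)\to0$. So $e$, $M$ and the two-time correlation become translation invariant over bounded windows.

Apply the above with $\lambda=0$ and $s=-\infty$, branching at $t-\tau$. Along a subsequence of ages, $Q(t|t-\tau)\to c(2\tau)$, with the same function $c$ for all $\tau$. This proves the claim on $\mu(t)$ and gives $Q(t|t-\tau)\ge q(t)-o(1)$. The opposite inequality follows from $c(\infty)=q_0$ and the monotonicity of $Q$ in $\tau$.

Finally, by (2) and (c), some $t^*\in[t-\tau+1,t]$ has $\mathcal I(t^*|t-\tau)=O(1/\tau)$. Hence $S(t^*|t-\tau)\ge S_{\rm in}(q(t))-o(1)$. Between $t^*$ and $t$ the conditional free energy decreases, while $e$ and $M$ change by $o(1)$. The bound therefore holds at $t$. $\square$

### C. Proof of Lemma 2

Let $Z_*$ be the infimum of $Z_{m,V}$ over subspaces $V\ni m$ of dimension at most $n$. For points $z^1,\dots,z^n$, let $V_a$ be spanned by $m,z^1,\dots,z^{a-1}$. Integrating from the last point to the first,

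$$
Z_*^n\le\int\exp\sum_a\big[-\beta H(z^a)-\Lambda|\Pi_{V_a}(z^a-m)|^2\big]\,d\omega^{\otimes n}.
$$

The region where some projection exceeds $\eta\sqrt N$ contributes at most $e^{N(n\beta K-\Lambda\eta^2)}$. This is negligible for large $\Lambda$.

In the remaining region, all mutual overlaps are within $2\eta$ of $k$. The mean $\bar z$ is within $O(n^{-1/2}+\eta^{1/2})\sqrt N$ of $m$. Up to an error of this order per spin and per replica, we can factor out $e^{-n\beta H(m)}$ and replace the exponent by $-\beta X$, where

$$
X=\sum_aH(z^a)-nH(\bar z).
$$

We integrate over all tuples with these overlaps. The result depends on $m$ only through $k$, which we place on a finite grid. When the overlaps equal $k$, convexity of $\xi$ on $[0,1]$ gives

$$
\frac{\mathrm{Var}\,X}N=n\xi(1)+n(n-1)\xi(k)-n^2\xi\Big(k+\frac{1-k}n\Big)\le n\zeta(k).
$$

The density of a Gram matrix is proportional to its determinant to the power $(N-n-1)/2$. So the tuples have measure at most $[n(1-k)^{n-1}]^{N/2}$, up to a factor whose rate vanishes with $\eta$.

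Markov's inequality now gives (7). We choose $n$ large, then $\eta$ small, then $\Lambda$ large. $\square$

### D. Proof of Lemma 3

Prolong the trajectory to negative times by a stationary free Brownian motion on the sphere. Let $X=X(J,\sigma_u)$ satisfy $|X|\le2\sqrt N$ and have a Jacobian of norm $O(1)$. Its conditional expectation given $J$ and the past up to time $v$ is a martingale $X_v$ that starts from $\mathbb E[X|J]$.

We have $dX_v=A_v\,dW_v$ with $\int\|A_v\|^2dv=O(1)$. This follows from (c) for $v\ge0$, and from the exponential contraction of gradients by the free diffusion for $v<0$.

The Hessian of $ND$ is $\nabla^2H+2\sqrt{\xi''}$ plus a positive rank-one term. By (b), its negative part has trace $o(N)$, uniformly on the ball. Itô's formula then shows that $\mathbb ED(X_v)$ is nondecreasing, up to $o(1)$.

Next we show that $\alpha(t)=\frac1N\mathbb E\,|\mathbb E[\sigma_t|J]|^2$ tends to zero. The mean over $J$ of $\mathbb E[\sigma_t|J]$ vanishes by rotational invariance. Let $\sigma'$ be an independent run with the same $J$. The Gaussian Poincaré inequality, (c) and (17) give

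$$
\alpha(t)\le O(1)\int_0^t\!\!\int_0^t\mathbb E\,|\xi'(\langle\sigma_u,\sigma'_v\rangle)|\,du\,dv+o(1).
$$

The overlap concentrates, and its mean is at most $\sqrt{\alpha(u)\alpha(v)}$ in absolute value. Thus $\alpha(t)\le O(1)\int_0^t\alpha+o(1)$, and Gronwall's lemma gives $\alpha\to0$.

Taking $X=m_{t|v}$ now proves the first pair of inequalities.

For the last one, write $m=m_{t|u}$ and $Y=G(m)-\mathbb E[G(m)|J]$. Take $X=m-\epsilon Y$, with $\epsilon$ a small constant depending on $K_0$. Since $\mathbb E[X|J]=\mathbb E[\sigma_t|J]$, we have $\mathbb ED(X)\ge-o(1)$. Taylor's formula gives

$$
\mathbb ED(X)\le\mathbb ED(m)-\frac\epsilon{2N}\,\mathbb E|Y|^2+o(1).\qquad\square
$$

### E. Proof of Theorem 2

**Many equidistant points.** Let $\mathcal N$ be a separated set as in the theorem. By volume, $\log|\mathcal N|=O(N)$. We apply stochastic localization [20]: draw $w$ uniformly from $\mathcal N$ and observe $\lambda w+B_\lambda$, where $B$ is a Brownian motion. The posterior covariance obeys

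$$
\tfrac d{d\lambda}\mathbb E\,\mathrm{Tr\,Cov}=-\mathbb E\,\mathrm{Tr\,Cov}^2,
$$

and the information acquired is at most $\lambda N/2$. Some $\lambda\le N^{-1/2}$ therefore has $\mathbb E\,\mathrm{Tr\,Cov}^2\le N^{3/2}$. By Markov's inequality, some posterior has entropy at least $\log|\mathcal N|-2\sqrt N$ and $\mathrm{Tr\,Cov}^2\le3N^{3/2}$.

The overlap of two samples from this posterior concentrates at $k=\langle m,m\rangle$, where $m$ is its mean. Since $\mathcal N$ lies in the ball, $1-k\le\delta$.

If $1-k<\epsilon^2/4$, separation forces two samples to coincide with probability $1-o(1)$. Then $\log|\mathcal N|=o(N)$, and we are done.

Otherwise fix $n$ and $\kappa>0$. With probability $1-o(1)$, all mutual overlaps of $n$ samples are within $\kappa$ of $k$. Comparing entropies, $\mathcal N$ contains at least $|\mathcal N|^ne^{-o(N)}$ such $n$-tuples.

From now on $n=\lceil\kappa^{-1/2}\rceil$ and $\gamma=\kappa^2$. We let $\kappa\to0$ at fixed $\eta>0$, and then $\eta\to0$. Errors per spin and per replica that vanish in this limit are omitted. The choice of $n$ ensures both $n\kappa\to0$ and $n^{-1}\log(1/\kappa)\to0$. We place $k$ on a grid of spacing $\kappa$.

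**From points to volumes.** To each $w\in\mathcal N$ attach the ellipsoid

$$
\Big\{z\in\mathbb R^N:\ \big|\,[(\nabla^2H(w)+\mu)^2+\eta^2]^{1/2}(z-w)\big|\le\kappa\sqrt N\Big\}.
$$

It lies within $\kappa\sqrt N/\eta$ of $w$, so the ellipsoids are disjoint for small $\kappa$. On it,

$$
|\nabla H(z)+\mu z-f|\le\kappa'\sqrt N,\qquad \kappa'=\kappa+O(\kappa^2/\eta^2).
$$

By (b), its log-volume per spin is at least $\frac12\log(2\pi e\kappa^2)-\ell$, where

$$
\ell=\tfrac12\log\xi''(1)-\tfrac12+\frac{\mu^2}{4\xi''(1)} .
$$

This $\ell$ equals the logarithmic potential of the semicircle at $\mu$ inside the support, and bounds it from above outside.

Put $g^a=\nabla H(z^a)+\mu z^a$. The products of ellipsoids lie in the set $\mathcal V_k$ of tuples $(z^1,\dots,z^n)$ with two properties:

- Their Gram matrix $\Theta$ is entrywise within $O(\kappa/\eta)$ of the matrix with diagonal 1 and off-diagonal entries $k$.
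- $\sum_a|g^a-\bar g|^2\le n\kappa'^2N$, where the bar denotes the mean over $a$.

The set $\mathcal V_k$ depends neither on $f$ nor on the ball. This is the source of the uniformity.

**First moment.** We bound $\frac1{Nn}\log\mathbb E\,\mathrm{Vol}(\mathcal V_k)$ by three terms. Let $d=\xi'(1)-\xi'(k)$.

First, comparison with a Gaussian density bounds the volume allowed by the Gram constraint by $\frac12\log[2\pi e(1-k)]$.

Second, consider the components of the gradients orthogonal to the span of the $z^a$. In each direction they have covariance $\xi'(\Theta)$, and they are independent of the components in the span. After subtracting the mean over $a$, they form a Gaussian vector of dimension $(n-1)(N-n)$, with covariance $d$ up to $O(n\kappa/\eta)$. Bounding the probability of the ball by its volume times the maximal density gives $\frac12\log(e\kappa^2/d)$.

Third, $Y=\sum_a(z^a-\bar z)\cdot\nabla H(z^a)$ depends only on the components in the span. On $\mathcal V_k$ it equals $-Nn\mu(1-k)$ to leading order. By (17), its variance is $Nn[(1-k)d+(1-k)^2\xi''(1)]$ to leading order. The Gaussian tail gives

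$$
-\frac{\mu^2}{2\xi''(1)}\,\frac r{1+r},\qquad r=\frac{(1-k)\xi''(1)}d .
$$

Apply Markov's inequality on the finite grid of $k$, and divide by the volume of the ellipsoids. The terms in $\kappa$ cancel:

$$
\frac1N\log|\mathcal N|\le\frac12\log\frac{1-k}d+\frac12+\ell-\frac{\mu^2}{2\xi''(1)}\frac r{1+r}
=\frac12\log r-\frac{\mu^2}{4\xi''(1)}\,\frac{r-1}{r+1}.
$$

The right side is at most $\Sigma_\mu(1-k)\le\Sigma_\mu(\delta)$. For small $\eta$ and $\kappa$, the omitted errors are below $\iota$. $\square$
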